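\documentclass[12pt,reqno]{amsart}

\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[numbers,sort&compress]{natbib}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\begin{document}

\title[Embeddings of Kazhdan groups and the word problem]
{Embeddings of Kazhdan groups into group von Neumann algebras and the word problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Property (T), group von Neumann algebra, word problem, Fourier height, self-correction}

\makeatletter
\@namedef{subjclassname@2020}{\textup{2020} Mathematics Subject Classification}
\makeatother
\subjclass[2020]{Primary 46L10; Secondary 22D55, 20F10, 46L36}

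\begin{abstract}
Let $\Gamma$ be a group with property $(T)$ and let $G$ be any discrete group.
We prove that every homomorphism from $\Gamma$ into the unitary group of $\mathcal L(G)$ sends the elements of length $n$ to operators whose Fourier series are concentrated in a ball of radius polynomial in $n$.
If $\Gamma$ is ICC and $\mathcal L(\Gamma)$ embeds into $\mathcal L(G)$, then the word problem of $\Gamma$ reduces in polynomial space to that of a finitely generated subgroup of $G$.
In particular, the factor of an ICC group with property $(T)$ determines whether the word problem is solvable, and determines its Turing degree.
The proof rests on a characterization of property $(T)$ by self-correction: from a perturbation of the generators in a representation, universal polynomials recover every group element with an error independent of its length.
\end{abstract}

\maketitle

\section{Introduction}

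The passage from a discrete group $G$ to its von Neumann algebra $\mathcal L(G)$, introduced by Murray and von Neumann \cite{MvN-43}, can erase almost everything about the group.
Connes \cite{Connes-76} proved that all countable amenable ICC groups give the hyperfinite type $\mathrm{II}_1$ factor $\mathcal R$.
At the other extreme, he conjectured that an ICC group with property~$(T)$ is determined by its factor.
Popa \cite{Popa-07} showed that it is determined up to countably many possibilities.
The conjecture itself was disproved in 2026; see Zhou \cite{Zhou-26} and the discussion there of counterexamples due to OpenAI.
It remains to find out what the factor of an arbitrary group with property~$(T)$ does remember.

How can such a factor sit inside another group factor?
Chifan, Drimbe, and Ioana \cite{CDI-23} embedded every separable type $\mathrm{II}_1$ factor into a factor generated by a representation of a group with property~$(T)$.
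Their question whether all separable type $\mathrm{II}_1$ factors embed into group factors \cite[Remark~1.1]{CDI-23} is therefore a question about homomorphisms from groups with property~$(T)$ into $\mathcal U(\mathcal L(G))$.
Fern\'andez Quero, Ioana, and Tan \cite{FIT-26} constructed separable factors that are not crossed products by any infinite group, and Ma \cite{Ma-26} showed that ultraproduct type $\mathrm{II}_1$ factors embed into no group von Neumann algebra.
In this paper, we prove a regularity theorem for all homomorphisms from a group with property~$(T)$ into $\mathcal U(\mathcal L(G))$, with no hypothesis on $G$.

We write $\tau$ for the normalized canonical trace on $M_m(\mathcal L(G))$ and $\|x\|_2=\tau(x^*x)^{1/2}$.
Embeddings are unital.
A discrete group $\Gamma$ with property~$(T)$ is finitely generated, and we fix a finite generating set $S$.
For a word $w$ in $S\cup S^{-1}$, let $|w|$ be its length and let $\overline w$ be the element of $\Gamma$ that it represents.
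If $H$ is a finitely generated group, we say that a function of $w$ is \emph{computable in polynomial space relative to $H$} if it is computed by an algorithm that uses space polynomial in $|w|$ and may ask whether words of polynomial length are trivial in $H$.

The separability argument of Connes \cite{Connes-80} and Popa \cite{Popa-86} shows that a factor with property~$(T)$ has few embeddings into a given separable factor.
Ozawa \cite{Ozawa-04} used an argument of this kind to rule out a universal separable type $\mathrm{II}_1$ factor, and Nicoara, Popa, and Sasyk \cite{NPS-07} applied it to twisted group factors.
These results count embeddings, but do not relate the word metrics or the relations of the two groups.
In measured group theory, a relation between word metrics is usually imposed as an integrability hypothesis; see \cite{BFS-13,DKLT-22}.
Our main theorem shows that property~$(T)$ forces a polynomial relation, and that this relation is effective.

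\begin{theorem}\label{thm main}
Let $\Gamma$ be a group with property $(T)$.
There exists $A\geqslant1$ with the following property.
Let $G$ be a discrete group, let $p$ be a projection in $\mathcal N=M_m(\mathcal L(G))$, and let $v\colon\Gamma\to\mathcal U(p\mathcal Np)$ be a homomorphism.
Then for every $\delta>0$, there exist a finitely generated subgroup $H\subseteq G$, a constant $K$, and contractions $y_w\in M_m(\mathbb C[H])$ such that, for all words $w$,
\begin{enumerate}
\item[$(1)$] $\|v_{\overline w}-y_w\|_2\leqslant\delta$;
\item[$(2)$] $y_w$ is supported in the ball of radius $K(1+|w|)^A$ in $H$;
\item[$(3)$] $\tau(y_w)$ belongs to $\mathbb Q(i)$ and is computable in polynomial space relative to $H$.
\end{enumerate}
\end{theorem}

For $m=1$ and $p=1$, taking $\delta=1/2$ bounds the Fourier height $h_G(x)=\sup_{g\in G}|\tau(xu_g^*)|$ of \cite{IPV-13} from below: for some constant $K'$,
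\begin{equation*}
	h_G(v_{\overline w})\geqslant\exp\bigl(-K'(1+|w|)^A\bigr).
\end{equation*}
Part $(3)$ gives an invariant of the factors of all ICC groups with property~$(T)$.

\begin{corollary}\label{cor word}
Let $\Gamma$ be an ICC group with property $(T)$ and let $G$ be a discrete group.
\begin{enumerate}
\item[$(1)$] If $\mathcal L(\Gamma)$ embeds into a nonzero corner of some $M_m(\mathcal L(G))$, then the word problem of $\Gamma$ is solvable in polynomial space relative to a finitely generated subgroup of $G$.
\item[$(2)$] If $\mathcal L(G)$ is isomorphic to an amplification $\mathcal L(\Gamma)^t$, then the word problems of $\Gamma$ and $G$ have the same Turing degree.
If one of them is solvable, or solvable in polynomial space, then so is the other.
\end{enumerate}
\end{corollary}

Property $(T)$ cannot be omitted, since the finitely generated amenable ICC groups include groups with solvable and with unsolvable word problem.

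The theorem also applies to separable factors that are not given as group factors.
Let $\sigma$ be the standard symplectic form on $\mathbb Z^4$.
For $\theta\in\mathbb R$, let $c_\theta(a,b)=e^{2\pi i\theta\sigma(a,b)}$ and
\begin{equation*}
	\mathcal M_\theta=\mathcal L_{c_\theta}(\mathbb Z^4)\rtimes\mathrm{Sp}_4(\mathbb Z).
\end{equation*}
By \cite{NPS-07}, a separable type $\mathrm{II}_1$ factor contains $\mathcal M_\theta$ for at most countably many $\theta$.
For group von Neumann algebras, we locate these parameters.

\begin{corollary}\label{cor twisted}
If $\mathcal M_\theta$ embeds into $\mathcal L(G)$, then the real number $\theta$ is computable from the word problem of a finitely generated subgroup of $G$.
In particular, if $\theta$ is not computable from the halting problem, then $\mathcal M_\theta$ does not embed into $\mathcal L(G)$ for any recursively presented group $G$.
\end{corollary}

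The theorem follows from Proposition~\ref{prop correction}, which does not involve $G$ and characterizes property~$(T)$.
Suppose that contractions $x_s$ approximate the unitaries $v_s$, $s\in S$, within $\varepsilon$ in $2$-norm.
Substituting them into a word $w$ approximates $v_{\overline w}$ only within $|w|\varepsilon$.
We replace $w$ by a noncommutative polynomial $q_w$, of degree polynomial in $|w|$, such that
\begin{equation*}
	\|v_{\overline w}-q_w(x)\|_2\leqslant C\varepsilon.
\end{equation*}
Here $C$ does not depend on $w$, and neither $C$ nor $q_w$ depends on $v$, on $x$, or on the ambient algebra.
That each $v_\gamma$ is close to \emph{some} element of $W^*(x)$ is a classical consequence of property~$(T)$ and the basic construction; see \cite{Christensen-79,Popa-86}.
We replace the basic construction by an algebraic identity that survives the limit $\varepsilon\to0$ and obtain one substitution that halves every error.
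Iterating it is in the spirit of von Neumann's restoring organs for unreliable circuits \cite{vN-56}.

We do not settle the question in \cite[Remark~1.1]{CDI-23}.
Our results constrain every group $G$ whose von Neumann algebra contains a given factor of the above kind, but they do not exclude all groups at once.

\section{Proof of the main theorem}

Let $\Gamma$ be a group generated by a finite set $S$.
Let $\mathcal A$ be the free unital $*$-algebra over $\mathbb Q$ on the letters
\begin{equation*}
	\mathcal X=\{X_s,X_s^*\colon s\in S\},
\end{equation*}
and let $q\mapsto\overline q$ be the unital $*$-homomorphism from $\mathcal A$ onto $\mathbb Q[\Gamma]$ that sends $X_s$ to $s$.
We identify words with monomials.
A \emph{lift} of a matrix $V$ over $\mathbb Q[\Gamma]$ is a matrix $Y$ over $\mathcal A$ with $\overline Y=V$.
The norm of a matrix $Y$ over $\mathcal A$ is the supremum of $\|Y(x)\|$ over all tuples $x=(x_s)_{s\in S}$ of Hilbert space contractions, and operator inequalities are required to hold at all such tuples.
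Matrices over $\mathbb Q[\Gamma]$ carry the norm coming from the full group $C^*$-algebra.

A \emph{Hilbert bimodule} is a real Hilbert space $\mathcal H$ with an orthogonal left action of $\Gamma$ and a commuting right action of $\mathcal A$, in which $X_s$ and $X_s^*$ act as mutually adjoint contractions.
Rectangular matrices over $\mathcal H$ form a Hilbert space with the $\ell^2$-norm of the entries.
For such a matrix $\eta$, we have $\|V\eta Y\|\leqslant\|V\|\,\|\eta\|\,\|Y\|$.

Let $\mathcal F=\mathbb Q[\Gamma]\otimes_{\mathbb Q}\mathcal A$ be the algebraic bimodule freely generated by $\xi=1\otimes1$, and let $\mathcal K$ be the kernel of the map $\gamma\xi q\mapsto\gamma\overline q$ from $\mathcal F$ to $\mathbb Q[\Gamma]$.
As a bimodule, $\mathcal K$ is generated by the elements
\begin{equation*}
	e_X=\overline X\xi-\xi X\qquad(X\in\mathcal X).
\end{equation*}
Indeed, they generate every $\overline q\xi-\xi q$ by telescoping, and an element $\sum_j\gamma_j\xi q_j$ of $\mathcal K$ equals $-\sum_j\gamma_j(\overline{q_j}\xi-\xi q_j)$.

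Let $\Phi$ be the set of positive semidefinite symmetric $\mathbb Q$-bilinear forms $\varphi\colon\mathcal K\times\mathcal K\to\mathbb R$ that are $\Gamma$-invariant and satisfy
\begin{equation*}
	\varphi(\eta X,\eta')=\varphi(\eta,\eta'X^*),\qquad
	\varphi(\eta X,\eta X)\leqslant\varphi(\eta,\eta),\qquad
	\sum_{X\in\mathcal X}\varphi(e_X,e_X)\leqslant1
\end{equation*}
for all $\eta,\eta'\in\mathcal K$ and $X\in\mathcal X$.
Separation and completion of $\mathcal K$ with respect to $\varphi$ give a Hilbert bimodule $\mathcal H_\varphi$ with norm $\|\cdot\|_\varphi$.
Since the $e_X$ generate $\mathcal K$, we have
\begin{equation}\label{eq bounded}
	\sup_{\varphi\in\Phi}\|\eta\|_\varphi<\infty\qquad(\eta\in\mathcal K).
\end{equation}
Hence the convex set $\Phi$ is compact in the topology of pointwise convergence.

Until Lemma~\ref{lem uniform}, we fix $\varphi\in\Phi$, omit it from the notation for norms, and denote elements of $\mathcal K$ and their images in $\mathcal H_\varphi$ by the same symbols.
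The symbol $\xi$ itself has no norm.
Our first lemma allows us to truncate polynomials.

\begin{lemma}\label{lem calculus}
Let $\rho\geqslant1$ and $\kappa>0$.
\begin{enumerate}
\item[$(1)$] Let $V$ and $Y$ be self-adjoint matrices of norm at most $\rho$ over $\mathbb Q[\Gamma]$ and $\mathcal A$, respectively.
Let $\eta$ be a matrix over $\mathcal F$ such that $V\eta-\eta Y$ has entries in $\mathcal K$.
Then for every $f\in\mathbb Q[t]$, the matrix $f(V)\eta-\eta f(Y)$ has entries in $\mathcal K$, and
\begin{equation*}
	\|f(V)\eta-\eta f(Y)\|\leqslant\max_{[-\rho,\rho]}|f'|\cdot\|V\eta-\eta Y\|.
\end{equation*}
\item[$(2)$] There exists $f\in\mathbb Q[t]$ with $f(0)=0$ and $f(1)=1$ such that $-\kappa\leqslant f\leqslant2$ and $|f'|\leqslant1+\kappa$ on $[-\rho,\rho]$.
\item[$(3)$] There exists an odd $f\in\mathbb Q[t]$ with $f(1)=1$ such that $|f|\leqslant1$ and $|f'|\leqslant9$ on $[-\rho,\rho]$.
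\end{enumerate}
\end{lemma}

\begin{proof}
Write $f(t)-f(u)=F(t,u)(t-u)$ with $F\in\mathbb Q[t,u]$, and substitute left multiplication by $V$ for $t$ and right multiplication by $Y$ for $u$.
On matrices over $\mathcal H_\varphi$, these are commuting self-adjoint operators of norm at most $\rho$.
The spectral theorem gives $(1)$.

For $(2)$, take a $C^1$ function that equals $t$ on $[0,1]$, takes values in $[-\kappa/2,3/2]$, and has derivative in $[0,1]$.
Approximate it in $C^1[-\rho,\rho]$ by a rational polynomial and restore the values at $0$ and $1$ by adding a small affine function.
In the same way, we find an odd $h\in\mathbb Q[t]$ with $h(1)=1$ such that $|h|\leqslant2$ and $|h'|\leqslant2$ on $[-\rho,\rho]$.
Then $f=(3h-h^3)/2$ satisfies $(3)$.
\end{proof}

We next measure the part of the error that no choice of lift can remove.
For $\gamma\in\Gamma$, the closure of
\begin{equation*}
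	\bigl\{(\gamma\xi-\xi y,\ \gamma^{-1}\xi-\xi y^*)\colon y\in\mathcal A,\ \overline y=\gamma\bigr\}
\end{equation*}
is a closed affine subspace of $\mathcal H_\varphi\oplus\mathcal H_\varphi$.
Let $r(\gamma)$ be the first coordinate of its element of least norm.
Replacing $y$ by $y^*$ shows that the second coordinate is $r(\gamma^{-1})$.
Clearly, $r(e)=0$.
Let
\begin{equation*}
	\psi(\gamma)=\tfrac12\bigl(\|r(\gamma)\|^2+\|r(\gamma^{-1})\|^2\bigr).
\end{equation*}

\begin{lemma}\label{lem negative}
Let $\gamma_1,\ldots,\gamma_n\in\Gamma$, with repetitions allowed, and let
\begin{equation*}
	V=\frac1n\bigl(\gamma_i^{-1}\gamma_j\bigr)_{i,j},\qquad
	R=\frac1n\bigl(r(\gamma_i^{-1}\gamma_j)\bigr)_{i,j}.
\end{equation*}
\begin{enumerate}
\item[$(1)$] There exist self-adjoint lifts $Y_k$ of $V$ such that $-1/k\leqslant Y_k\leqslant2$ and $V\xi-\xi Y_k\to R$.
\item[$(2)$] If $J=\operatorname{diag}(J_1,\ldots,J_n)$, where $J_i=\pm1$ and $\sum_iJ_i=0$, then
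\begin{equation*}
	\|VJR\|^2\leqslant-\frac1{n^2}\sum_{i,j=1}^nJ_iJ_j\,\psi(\gamma_i^{-1}\gamma_j).
\end{equation*}
\end{enumerate}
In particular, $\psi$ is conditionally negative definite.
\end{lemma}

\begin{proof}
In a self-adjoint lift $Y$ of $V$, the entries above the diagonal can be chosen independently, and the diagonal entries can be taken to be $1/n$.
Hence $R$ is the element of least norm in the closure of the set of all $V\xi-\xi Y$.
It follows that
\begin{equation}\label{eq orthogonal}
	\langle R,\xi q\rangle=0\qquad\bigl(q=q^*\in M_n(\mathcal A),\ \overline q=0\bigr).
\end{equation}
Choose self-adjoint lifts $Y_k'$ with $V\xi-\xi Y_k'\to R$.
Let $f_k$ be given by Lemma~\ref{lem calculus}(2) for $\kappa=1/k$ and $\rho=1+\|Y_k'\|$.
Since $V$ is a projection, $f_k(V)=V$, so $Y_k=f_k(Y_k')$ is again a self-adjoint lift of $V$.
Lemma~\ref{lem calculus}(1) gives $\limsup_k\|V\xi-\xi Y_k\|\leqslant\|R\|$.
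By the minimality of $R$, this proves $(1)$.

Since $\sum_iJ_i=0$, we have $VJV=0$.
Let $Y=Y_k$ and $D=V\xi-\xi Y$.
Using $\xi Y=V\xi-D$ twice, we obtain
\begin{equation}\label{eq quadratic}
	\xi(Y-Y^2)=-D+VD+DY,\qquad
	\xi YJY=-VJD-DJY.
\end{equation}
Consider the self-adjoint matrix
\begin{equation*}
	q=J(Y-Y^2)J+JYJY+YJYJ.
\end{equation*}
Then $\overline q=0$, and $\|\xi q\|\leqslant10\|D\|$ by \eqref{eq quadratic}.
With $\alpha=\langle JDJ,VD+DY\rangle$, the same identities give
\begin{align*}
	\langle D,\xi J(Y-Y^2)J\rangle&=-\langle JDJ,D\rangle+\alpha,\\
	\langle D,\xi(JYJY+YJYJ)\rangle&=-\|VJD\|^2-\langle DJ,DJY\rangle-\alpha.
\end{align*}
Adding these equations and using \eqref{eq orthogonal} and $Y\geqslant-1/k$, we get
\begin{align*}
	\|VJD\|^2+\langle JDJ,D\rangle
	&=-\langle DJ,DJY\rangle-\langle D-R,\xi q\rangle\\
	&\leqslant\tfrac1k\|D\|^2+10\|D-R\|\,\|D\|.
\end{align*}
Letting $k\to\infty$ yields $\|VJR\|^2\leqslant-\langle JRJ,R\rangle$, which is $(2)$.

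Since repetitions are allowed, $(2)$ gives $\sum_{i,j}c_ic_j\psi(\gamma_i^{-1}\gamma_j)\leqslant0$ for all integers $c_i$ with sum zero.
By homogeneity and density, the same holds for real numbers with sum zero.
\end{proof}

A \emph{correction} is a triple $\mathfrak c=(\Theta,\beta,\xi')$ consisting, for some $d\geqslant1$, of a unital $*$-homomorphism $\Theta\colon\mathcal A\to M_d(\mathcal A)$ with $\|\Theta(X)\|\leqslant1$ for $X\in\mathcal X$, a row $\beta\in M_{1,d}(\mathcal A)$ with $\|\beta\|\leqslant1$, and a row $\xi'\in M_{1,d}(\mathcal F)$, such that
\begin{equation}\label{eq correction}
	\overline X\xi'-\xi'\Theta(X)\quad(X\in\mathcal X),\qquad
	\xi'-\xi\beta,\qquad
	\xi'\beta^*-\xi
\end{equation}
all have entries in $\mathcal K$.
Its \emph{error} at $\varphi$ is
\begin{equation*}
	E_{\mathfrak c}(\varphi)=\sum_{X\in\mathcal X}\|\overline X\xi'-\xi'\Theta(X)\|_\varphi^2.
\end{equation*}
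Property $(T)$ enters through the following lemma.

\begin{lemma}\label{lem single}
If $\Gamma$ has property $(T)$, then $\inf_{\mathfrak c}E_{\mathfrak c}(\varphi)=0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem negative} and the Delorme--Guichardet theorem \cite[Sections~2.10 and~2.12]{BHV-08}, there exist an orthogonal representation $\pi$ of $\Gamma$ and a vector $\zeta$ such that
\begin{equation*}
	\psi(\gamma)=\|\pi(\gamma)\zeta-\zeta\|^2\qquad(\gamma\in\Gamma).
\end{equation*}
We may assume that $\zeta$ is orthogonal to the invariant vectors, so that $0$ belongs to the closed convex hull of $\pi(\Gamma)\zeta$.
Let $M=2\|\zeta\|+1$ and fix $0<\kappa<1/2$.
Choose $\gamma_1,\ldots,\gamma_d\in\Gamma$ such that
\begin{equation*}
	\zeta_0=\frac1d\sum_{i=1}^d\pi(\gamma_i)\zeta
\end{equation*}
has norm less than $\kappa$.
By repeating the list, we may assume that $d$ is a square.
Let
\begin{equation*}
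	b=d^{-1/2}(\gamma_1,\ldots,\gamma_d),\qquad
	R_\gamma=\frac1d\bigl(r(\gamma_i^{-1}\gamma\gamma_j)\bigr)_{i,j}\quad(\gamma\in\Gamma).
\end{equation*}
Then $bb^*=1$ and $\|R_e\|\leqslant2\|\zeta\|$.

For $s\in S$, apply Lemma~\ref{lem negative}(2) to the list $\gamma_1,\ldots,\gamma_d,s\gamma_1,\ldots,s\gamma_d$ and $J=\operatorname{diag}(1_d,-1_d)$.
In this case,
\begin{equation*}
	V=\tfrac12(b,sb)^*(b,sb),\qquad
	R=\frac12\begin{pmatrix}R_e&R_s\\R_{s^{-1}}&R_e\end{pmatrix},
\end{equation*}
and the inequality reads
\begin{equation*}
	\tfrac18\bigl(\|sbR_e-bR_s\|^2+\|s^{-1}bR_e-bR_{s^{-1}}\|^2\bigr)
	\leqslant\tfrac12\|\zeta_0-\pi(s)\zeta_0\|^2<2\kappa^2.
\end{equation*}
Thus, $\|\overline XbR_e-bR_{\overline X}\|<4\kappa$ for every $X\in\mathcal X$.

By Lemma~\ref{lem negative}(1), there is a self-adjoint lift $Y$ of $b^*b$ with $-\kappa\leqslant Y\leqslant2$ such that $D=b^*b\xi-\xi Y$ is as close to $R_e$ as we wish.
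By the definition of $r$, there are lifts $Y_X$ of $b^*\overline Xb$ with $Y_{X^*}=Y_X^*$ such that $D_X=b^*\overline Xb\xi-\xi Y_X$ is as close to $R_{\overline X}$ as we wish.
Since
\begin{equation*}
	b\xi Y=b\xi-bD,\qquad b\xi Y_X=\overline Xb\xi-bD_X,
\end{equation*}
we can arrange that $\|D\|\leqslant M$ and
\begin{equation}\label{eq intertwine}
	\|\overline Xb\xi Y-b\xi Y_X\|=\|bD_X-\overline XbD\|<4\kappa\qquad(X\in\mathcal X).
\end{equation}
If $h(t)=(t-1)h_1(t)$ with $h_1\in\mathbb Q[t]$, then $b\xi h(Y)=-bDh_1(Y)$, and hence
\begin{equation}\label{eq vanish}
	\|b\xi h(Y)\|\leqslant M\max_{[-\kappa,2]}|h_1|.
\end{equation}

Let $a_0(t)=\max\{t,\kappa\}^{1/2}$ and $c_0=1/a_0$ on $[-\kappa,2]$.
The function $a_0(t)-tc_0(t)$ vanishes for $t\geqslant\kappa$ and is bounded in absolute value by $2\sqrt\kappa$, hence by $4\sqrt\kappa\,|t-1|$.
Let $L=1+\max_X\|Y_X\|$.
Approximating the continuous functions $(a_0(t)-1)/(t-1)$ and $(c_0(t)-1)/(t-1)$ uniformly by rational polynomials, we find $a,c\in\mathbb Q[t]$ with $a(1)=c(1)=1$ such that, on $[-\kappa,2]$,
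\begin{equation*}
	|a(t)-tc(t)|\leqslant5\sqrt\kappa\,|t-1|,\qquad
	|c(t)|\leqslant\frac2{\sqrt\kappa},\qquad
	|1-a(t)c(t)|\leqslant\frac\kappa L|t-1|.
\end{equation*}
Let
\begin{equation*}
	\xi'=b\xi a(Y),\qquad T_X=c(Y)Y_Xc(Y).
\end{equation*}
Then $T_{X^*}=T_X^*$, and
\begin{align*}
	\overline X\xi'-\xi'T_X
	={}&\overline Xb\xi\bigl(a(Y)-Yc(Y)\bigr)+\bigl(\overline Xb\xi Y-b\xi Y_X\bigr)c(Y)\\
	&+b\xi\bigl(1-a(Y)c(Y)\bigr)Y_Xc(Y).
\end{align*}
All three terms have entries in $\mathcal K$.
By \eqref{eq intertwine} and \eqref{eq vanish},
\begin{equation*}
	\|\overline X\xi'-\xi'T_X\|\leqslant5M\sqrt\kappa+8\sqrt\kappa+2M\sqrt\kappa=(7M+8)\sqrt\kappa.
\end{equation*}

It remains to replace the $T_X$ by contractions.
Let $f$ be given by Lemma~\ref{lem calculus}(3) for $\rho=1+\max_X\|T_X\|$.
For $s\in S$, let
\begin{equation*}
	V_s=\begin{pmatrix}0&s\\s^{-1}&0\end{pmatrix},\qquad
	W_s=\begin{pmatrix}0&T_{X_s}\\T_{X_s}^*&0\end{pmatrix}.
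\end{equation*}
Since $f$ is odd and $f(1)=1$, we have $f(V_s)=V_s$, and $f(W_s)$ is a self-adjoint contraction with zero diagonal blocks.
Define $\Theta(X_s)$ to be its upper right block.
Lemma~\ref{lem calculus}(1), applied to $V_s$, $W_s$, and $\operatorname{diag}(\xi',\xi')$, shows that each $\overline X\xi'-\xi'\Theta(X)$ has entries in $\mathcal K$ and that
\begin{equation*}
	\sum_{X\in\mathcal X}\|\overline X\xi'-\xi'\Theta(X)\|^2\leqslant81\,|\mathcal X|\,(7M+8)^2\kappa.
\end{equation*}
Finally, choose words $w_i$ representing $\gamma_i$ and let $\beta=d^{-1/2}(w_1,\ldots,w_d)$.
Then $\|\beta\|\leqslant1$ and $\overline\beta=b$.
The image of $\xi'$ in $M_{1,d}(\mathbb Q[\Gamma])$ is $b\,a(b^*b)=b$, so $\xi'-\xi\beta$ and $\xi'\beta^*-\xi$ have entries in $\mathcal K$.
Thus, $(\Theta,\beta,\xi')$ is a correction.
Since $M$ does not depend on $\kappa$, its error tends to zero with $\kappa$.
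\end{proof}

A minimax argument removes the dependence on $\varphi$.

\begin{lemma}\label{lem uniform}
If $\Gamma$ has property $(T)$, then there exists a correction $\mathfrak c$ such that $E_{\mathfrak c}(\varphi)\leqslant1/4$ for every $\varphi\in\Phi$.
\end{lemma}

\begin{proof}
Each $E_{\mathfrak c}$ is a continuous affine function on $\Phi$.
By Lemma~\ref{lem single} and compactness, there are corrections $\mathfrak c_j=(\Theta^{(j)},\beta^{(j)},\xi^{(j)})$, $1\leqslant j\leqslant l$, such that $\min_jE_{\mathfrak c_j}<1/8$ on $\Phi$.
The image of $\Phi$ under $(E_{\mathfrak c_j})_j$ is then a compact convex subset of $\mathbb R^l$ disjoint from $[1/8,\infty)^l$.
Separating these sets gives a unit vector $(\lambda_j)\in\mathbb R^l$ such that $\sum_j\lambda_j^2E_{\mathfrak c_j}\leqslant1/8$ on $\Phi$.
Rational points are dense in the unit sphere, so we may take $\lambda_j\in\mathbb Q$ after replacing $1/8$ by $1/4$.
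The triple
\begin{equation*}
	\Theta=\bigoplus_{j=1}^l\Theta^{(j)},\qquad
	\beta=(\lambda_1\beta^{(1)},\ldots,\lambda_l\beta^{(l)}),\qquad
	\xi'=(\lambda_1\xi^{(1)},\ldots,\lambda_l\xi^{(l)})
\end{equation*}
is a correction because $\sum_j\lambda_j^2=1$, and its error is $\sum_j\lambda_j^2E_{\mathfrak c_j}$.
\end{proof}

For a vector $\eta$ in a Hilbert bimodule, let
\begin{equation*}
	\varepsilon(\eta)=\Bigl(\sum_{X\in\mathcal X}\|\overline X\eta-\eta X\|^2\Bigr)^{1/2}.
\end{equation*}
Given a finite set $F\subseteq\mathbb Q$, call a matrix \emph{$F$-elementary} if its entries belong to $F$, or if it is diagonal with diagonal entries in $\mathcal X\cup\{1\}$.

\begin{proposition}\label{prop correction}
The following conditions are equivalent.
\begin{enumerate}
\item[$(1)$] The group $\Gamma$ has property $(T)$.
\item[$(2)$] There exist a constant $C$ and polynomials $q_w\in\mathcal A$, indexed by words, such that
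\begin{equation*}
	\|\overline w\eta-\eta q_w\|\leqslant C\varepsilon(\eta)
\end{equation*}
for every word $w$ and every vector $\eta$ in every Hilbert bimodule.
\end{enumerate}
In this case, we can arrange that $\|q_w\|\leqslant1$ and that $\deg q_w\leqslant K(1+|w|)^A$ for some constants $K$ and $A$.
Moreover, for some finite set $F\subseteq\mathbb Q$, an expression of $q_w$ as a product of $F$-elementary matrices can be computed from $w$ in polynomial time.
\end{proposition}

\begin{proof}
Assume $(2)$.
Every orthogonal representation of $\Gamma$ is a Hilbert bimodule in which all letters act as the identity.
The trivial representation shows that $q_w(1,\ldots,1)=1$.
Hence $\sup_{\gamma\in\Gamma}\|\gamma\eta-\eta\|\leqslant C\varepsilon(\eta)$ in every orthogonal representation.
If $C\varepsilon(\eta)<\|\eta\|$, then the element of least norm in the closed convex hull of $\Gamma\eta$ is a nonzero invariant vector.
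This proves $(1)$.

Assume $(1)$, and let $(\Theta,\beta,\xi')$ be the correction in Lemma~\ref{lem uniform}.
By \eqref{eq bounded}, the norms of $\xi'-\xi\beta$ and $\xi'\beta^*-\xi$ are bounded by a constant $C_0$ uniformly on $\Phi$.
Let $\eta$ be a vector in a Hilbert bimodule $\mathcal H$, and let $\eta'\in M_{1,d}(\mathcal H)$ be obtained by substituting $\eta$ for $\xi$ in $\xi'$.
Letting $q\in\mathcal A$ act on the right by $\Theta(q)$ makes $M_{1,d}(\mathcal H)$ a Hilbert bimodule.
For every $t>\varepsilon(\eta)$, the substitution $\xi\mapsto\eta/t$ pulls back the inner product of $\mathcal H$ to a form in $\Phi$.
It follows that
\begin{equation}\label{eq step}
	\varepsilon(\eta')\leqslant\tfrac12\varepsilon(\eta),\qquad
	\|\eta'-\eta\beta\|\leqslant C_0\varepsilon(\eta),\qquad
	\|\eta'\beta^*-\eta\|\leqslant C_0\varepsilon(\eta).
\end{equation}

We iterate this construction.
Let $\Theta_k\colon\mathcal A\to M_{d^k}(\mathcal A)$ be obtained by applying $\Theta$ entrywise $k$ times.
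Since the $\Theta(X)$ are contractions, $\Theta_k$ does not increase the norm of any matrix.
Hence
\begin{equation*}
	\beta_k=\Theta_k(\beta)\in M_{d^k,d^{k+1}}(\mathcal A),\qquad
	B_k=\beta_0\beta_1\cdots\beta_{k-1}\in M_{1,d^k}(\mathcal A)
\end{equation*}
are contractions, where $B_0=1$.
Let $\mathcal H_k$ be $M_{1,d^k}(\mathcal H)$ with the right action given by $\Theta_k$.
Starting from $\eta_0=\eta$, we obtain from \eqref{eq step} vectors $\eta_k\in\mathcal H_k$ such that $\varepsilon(\eta_k)\leqslant2^{-k}\varepsilon(\eta)$ and
\begin{equation*}
	\|\eta_{k+1}-\eta_k\beta_k\|\leqslant2^{-k}C_0\varepsilon(\eta),\qquad
	\|\eta_{k+1}\beta_k^*-\eta_k\|\leqslant2^{-k}C_0\varepsilon(\eta).
\end{equation*}
Telescoping gives
\begin{equation*}
	\|\eta_k-\eta B_k\|\leqslant2C_0\varepsilon(\eta),\qquad
	\|\eta_kB_k^*-\eta\|\leqslant2C_0\varepsilon(\eta).
\end{equation*}
For a word $w$ of length $n$, let $k\geqslant0$ be the least integer with $2^k\geqslant n$, and let
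\begin{equation*}
	q_w=B_k\Theta_k(w)B_k^*.
\end{equation*}
Then $\|q_w\|\leqslant1$.
Telescoping along $w$ in $\mathcal H_k$ gives $\|\overline w\eta_k-\eta_k\Theta_k(w)\|\leqslant n\varepsilon(\eta_k)\leqslant\varepsilon(\eta)$.
Since
\begin{equation*}
	\overline w\eta-\eta q_w
	=\overline w(\eta-\eta_kB_k^*)+\bigl(\overline w\eta_k-\eta_k\Theta_k(w)\bigr)B_k^*+(\eta_k-\eta B_k)\Theta_k(w)B_k^*,
\end{equation*}
condition $(2)$ holds with $C=4C_0+1$.

We now estimate the size of $q_w$.
Listing the monomials in a matrix over $\mathcal A$ expresses it as $P\Delta_1\cdots\Delta_lQ$, where $P$ and $Q$ are rational matrices and the $\Delta_j$ are diagonal with diagonal entries in $\mathcal X\cup\{1\}$.
Fix such expressions for $\beta$ and for $\Theta(X)$, $X\in\mathcal X\cup\{1\}$.
After padding, the number and the sizes of the factors of $\Theta(X)$ do not depend on $X$.
Let $F$ consist of $0$, $1$, and the entries of all the rational factors, and let $N\geqslant2$ bound the numbers and the sizes of all the factors.
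Applied to a rational matrix, $\Theta$ replaces each entry by a scalar $d\times d$ block.
Applied to a diagonal matrix with diagonal entries in $\mathcal X\cup\{1\}$, it gives a direct sum of matrices $\Theta(X)$, which we factor term by term.
Thus, $\Theta$ turns an $F$-elementary matrix into a product of at most $N$ such matrices, whose sizes are at most $N$ times larger.
Consequently, $q_w$ is a product of at most $(1+n+2kN)N^k$ matrices that are $F$-elementary and have size at most $N^{k+1}$.
Since $k\leqslant n$ and $N^k\leqslant(2n+2)^{\log_2N}$, this product is computable in polynomial time, and the degree bound holds with $A=1+\log_2N$.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm main}]
Let $C$, $K$, $A$, and $q_w$ be given by Proposition~\ref{prop correction}, and let $\varepsilon=\delta/(1+C|\mathcal X|^{1/2})$.
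By the Kaplansky density theorem, there are contractions $z$ and $x_s$, $s\in S$, in $M_m(\mathbb Q(i)[G])$ such that
\begin{equation*}
	\|p-z\|_2\leqslant\varepsilon,\qquad\|v_s-x_s\|_2\leqslant\varepsilon.
\end{equation*}
Let $H$ be the subgroup generated by the union of their supports, with the corresponding word metric.
Regard $pL^2(\mathcal N)$ as a real Hilbert space.
It is a Hilbert bimodule in which $\gamma$ acts by left multiplication by $v_\gamma$ and $X_s$ acts by right multiplication by $x_s$.
Since $v_sp-px_s=p(v_s-x_s)$ and $v_s^*p-px_s^*=p(v_s-x_s)^*$, the vector $p$ satisfies $\varepsilon(p)\leqslant|\mathcal X|^{1/2}\varepsilon$.
Let $y_w=zq_w(x)$.
Then $y_w$ is a contraction, and
\begin{equation*}
	\|v_{\overline w}-y_w\|_2
	\leqslant\|v_{\overline w}-pq_w(x)\|_2+\|p-z\|_2\leqslant\delta.
\end{equation*}
This proves $(1)$.
The support of $y_w$ lies in the ball of radius $1+\deg q_w$, which proves $(2)$ after increasing $K$.

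To prove $(3)$, write $q_w$ as a product of $F$-elementary matrices, and expand this product together with the Fourier series of $z$, $x_s$, and $x_s^*$.
This expresses $m\tau(y_w)$ as a sum indexed by strings of polynomial length.
Each summand is a product of polynomially many numbers from a fixed finite subset of $\mathbb Q(i)$, multiplied by the trace of $u_h$ for a word $h$ of polynomial length in the generators of $H$.
Both the numbers and the word $h$ are computable in polynomial time from $w$ and the index.
The trace of $u_h$ is $1$ if $h$ is trivial in $H$ and is $0$ otherwise.
All summands have a common denominator with polynomially many digits, so adding them one at a time uses polynomial space.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor word}]
Let $v_\gamma\in pM_m(\mathcal L(G))p$ be the images of the canonical unitaries of $\mathcal L(\Gamma)$.
By the uniqueness of the trace on a finite factor, $\tau(v_e)=\tau(p)$ and $\tau(v_\gamma)=0$ for $\gamma\ne e$.
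Apply Theorem~\ref{thm main} with $\delta=\tau(p)/3$, and fix a rational number $t_0$ with $\delta<t_0<2\delta$.
Then $\overline w=e$ if and only if $\operatorname{Re}\tau(y_w)>t_0$.
This proves $(1)$.

In the situation of $(2)$, the group $G$ is countable and ICC, and it has property $(T)$ by \cite{CJ-85,Popa-86}.
Each of the two factors is a corner of a matrix algebra over the other, so $(1)$ applies in both directions.
The word problem of a finitely generated subgroup of a finitely generated group reduces in linear time to that of the whole group.
Hence each of the two word problems is solvable in polynomial space relative to the other group, and $(2)$ follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor twisted}]
Let $\Lambda$ be the set $\mathbb Z^4\times\mathbb Z$ with multiplication
\begin{equation*}
	(a,k)(b,l)=(a+b,\ k+l+\sigma(a,b)),
\end{equation*}
and let $\Gamma=\Lambda\rtimes\mathrm{Sp}_4(\mathbb Z)$.
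This is a central extension of the group $\mathbb Z^4\rtimes\mathrm{Sp}_4(\mathbb Z)$, which has property $(T)$.
Its abelianization is finite because $(0,2)$ is a commutator.
Hence $\Gamma$ has property $(T)$; see \cite[Sections~1.5 and~1.7]{BHV-08}.
An embedding of $\mathcal M_\theta$ into $\mathcal L(G)$ gives a homomorphism $v\colon\Gamma\to\mathcal U(\mathcal L(G))$ that sends the central element $(0,1)$ to $e^{2\pi i\theta}1$.

Apply Theorem~\ref{thm main} with $\delta=1/10$ to words representing $(0,2^k)$.
From the word problem of $H$, we can compute $2^k\theta$ modulo $1$ with error less than $1/20$, for every $k\geqslant0$.
An approximation of $\theta$ modulo $1$ within $2^{-k}/20$ and an approximation of $2^{k+1}\theta$ modulo $1$ within $1/20$ together give $\theta$ modulo $1$ within $2^{-k-1}/20$.
By induction, $\theta$ is computable from the word problem of $H$.
If $G$ is recursively presented, then the word problem of $H$ is recursively enumerable, and hence computable from the halting problem.
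\end{proof}

\end{document}
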